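\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Buchdahl inequality without symmetry]{The Buchdahl inequality for static bodies\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Buchdahl--Andr\'easson bound on the mass of a static body with no symmetry assumption, in every dimension. In dimension three, if the energy density is nonnegative and dominates the sum of the principal pressures, then the mass of the body is less than two thirds of its capacity. The constant is optimal, and for a spherical body the inequality reads $2\m/r<8/9.$ We also prove a sharp no-short-hair theorem for static black holes of arbitrary shape, and a form of the Buchdahl inequality involving the Brown--York mass.
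\end{abstract}


\maketitle

\section{Introduction}
\label{intro}

Let $(M^n,g),$ $n\geq 3,$ be a complete, connected, oriented Riemannian manifold whose boundary is compact and possibly empty. Given a smooth function $u$ on $M,$ we call $(M^n,g,u)$ a {\it static space with matter} when
\begin{equation}
\label{system}
\left\{
\begin{array}{ll}
\nabla^{2}u-(\Delta u)g=u\,(Ric-\rho g-S) & \hbox{in $M,$}\\
R=2\rho & \hbox{in $M,$}\\
u>0 & \hbox{in $M\setminus\partial M,$}\\
u=0 & \hbox{on $\partial M,$}
\end{array}
\right.
\end{equation}
for a smooth function $\rho,$ the {\it energy density}, and a smooth symmetric $2$-tensor $S,$ the {\it stress}. These are the Einstein equations for the metric $-u^2dt^2+g,$ and $\partial M$ is the horizon.

All such spaces are assumed to be {\it asymptotically flat}. This means that $M$ has one end, with coordinates in which $g_{ij}-\delta_{ij}$ and $u-1$ are $O_3(|x|^{-\tau})$ for some $\tau>\frac{n-2}{2},$ and that $\rho$ and $|S|$ are integrable. We write $\m$ for the ADM mass. Our only hypothesis on the matter is
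\begin{equation}
\label{energy}
\rho\geq 0,\qquad \rho\not\equiv 0,\qquad \tr S\leq \Omega\,\rho,
\end{equation}
for a constant $\Omega>0,$ with which we associate the number
$$\sigma=\frac{n-2}{n-2+2\Omega}\in(0,1).$$

Static spaces with matter describe self-gravitating bodies in equilibrium. Collisionless (Vlasov) matter and Yang--Mills fields in dimension $n=3$ satisfy \eqref{energy} with $\Omega=1,$ so that $\sigma=1/3.$ The dominant energy condition gives \eqref{energy} with $\Omega=n.$ In contrast with perfect fluid stars \cite{MuA07}, these bodies need not be spherical. There are nonspherical static Vlasov solutions \cite{AKR} and static elastic bodies with no symmetry at all \cite{ABS}.

We say that a compact set $K\supset\partial M$ {\it contains the matter} if $\rho$ and $S$ vanish outside $K.$ We measure its size by the {\it capacity}
$$\capa(K)=\inf_f\frac{1}{(n-2)\omega_{n-1}}\int_M|\nabla f|^2dV.$$
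Here $\omega_{n-1}=|\mathbb{S}^{n-1}|,$ and $f$ runs over the Lipschitz functions equal to $0$ near $K$ and to $1$ near infinity. Two examples will guide the discussion.

\begin{example}
\label{ex1}
Put $U_0=1+\frac{\m}{2}|x|^{2-n}$ with $\m>0.$ The Schwarzschild space is given by $g=U_0^{\frac{4}{n-2}}\delta$ and $u=2/U_0-1$ on $\{U_0\leq 2\}.$ If $K$ is bounded by the centered sphere of area radius $r,$ on which $u=u_0,$ then
$$u_0^2=1-\frac{2\m}{r^{n-2}}\qquad\hbox{and}\qquad \m=(1-u_0)\capa(K).$$
\end{example}

\begin{example}
\label{ex2}
Fix $u_0\in(\sigma,1).$ Let $\beta$ be a smooth, concave, nondecreasing function such that $\beta(t)=t$ for $t\leq\frac{2}{1+u_0}$ and $\beta$ is constant for $t\geq\frac{2}{1+\sigma}.$ On $\mathbb{R}^n$ set $U=\beta(U_0),$ $g=U^{\frac{4}{n-2}}\delta$ and $u=2/U-1.$ This is a spherical shell satisfying \eqref{energy}, as we check in Section \ref{background}. It agrees with Example \ref{ex1} outside $K=\{u\leq u_0\}.$
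\end{example}

How much mass can a static body of given size hold? In 1959, Buchdahl \cite{Buchdahl} proved that a spherical perfect fluid of area radius $r,$ with density nonincreasing outwards, satisfies $2\m/r<8/9.$ Equivalently, its surface redshift $1/u-1$ is less than $2.$ Andr\'easson \cite{Andreasson} removed both isotropy and monotonicity. Under \eqref{energy}, and for nonnegative radial pressure, he obtained the sharp bound
\begin{equation}
\label{andreasson}
\frac{2\m}{r}\leq 1-\frac{1}{(1+2\Omega)^2}=1-\sigma^2\qquad(n=3).
\end{equation}
Another proof is due to Karageorgis and Stalker \cite{KS}, and higher dimensions were treated by Wright \cite{Wright}. All these arguments rest on the ordinary differential equations of spherical symmetry, which is one of the standing hypotheses of the theory (cf. \cite{CP}). The symmetry-free inequalities of \cite{Bray,Harvie,MiaoRatio} bound the mass from below. As far as we know, it has remained open whether \eqref{andreasson} extends to bodies of arbitrary shape.

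Our first result provides this extension. It allows any number of bodies and of black holes.

\begin{theorem}
\label{thmA}
Let $(M^n,g,u),$ $n\geq3,$ be a static space with matter satisfying \eqref{energy}, and let $K$ contain the matter. Then
\begin{equation}
\label{main}
\m<(1-\sigma)\capa(K)+\sigma\capa(\partial M).
\end{equation}
In particular, $\m<(1-\sigma)\capa(K)$ when $\partial M=\emptyset,$ and the constant $1-\sigma$ is optimal for every $n$ and $\Omega.$
\end{theorem}

By Example \ref{ex1}, for a spherical body this is exactly the inequality $2\m/r^{n-2}<1-\sigma^2.$ Both classical formulations of Buchdahl's theorem can be recovered in general. For a closed surface $\Sigma\subset M^3$ with mean curvature $H,$ the area radius and the Hawking mass are
$$r(\Sigma)=\sqrt{\frac{|\Sigma|}{4\pi}},\qquad \m_H(\Sigma)=\frac{r(\Sigma)}{2}\Big(1-\frac{1}{16\pi}\int_\Sigma H^2\Big).$$
We call $\Sigma$ an {\it enclosing sphere} if it bounds a smooth domain $K$ that contains the matter and whose exterior is diffeomorphic to the exterior of a ball in $\mathbb{R}^3.$

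\begin{corollary}
\label{corA}
In the setting of Theorem \ref{thmA}, suppose that $\partial M=\emptyset.$
\begin{enumerate}
\item We have $\max_{\partial K}u>\sigma.$ That is, the redshift is less than $\frac{2\Omega}{n-2}$ at some point of $\partial K.$
\item If $n=3,$ every enclosing sphere satisfies
$$\frac{2\m_H(\Sigma)}{r(\Sigma)}<1-\frac{1}{(1+2\Omega)^2}.$$
\end{enumerate}
\end{corollary}

The last constant is $8/9$ for Vlasov matter and $48/49$ under the dominant energy condition.

We next consider matter surrounding a black hole. N\'u\~nez, Quevedo and Sudarsky \cite{NQS} showed, for $n=3$ and under the weak energy condition and $\tr S\leq\rho,$ that spherical hair extends beyond $3/2$ times the horizon radius. They conjectured that black holes never have short hair. Hod \cite{Hod11} related this threshold to the photon sphere, and found that rotation can invalidate it \cite{Hod14}. Static hairy black holes need not be spherical \cite{KK}, and for them we measure length by the harmonic function $h$ with $h=0$ on $\partial M$ and $h\to1$ at infinity. In Example \ref{ex1} one has $h=u,$ and for $\Omega=1$ the set $\{h^2=\sigma\}$ is the photon sphere.

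\begin{theorem}
\label{thmB}
Let $(M^n,g,u),$ $n\geq3,$ be a static space with matter satisfying \eqref{energy}, with nonempty and possibly disconnected boundary. Then $\rho>0$ somewhere in $\{h^2>\sigma\}.$ Moreover, for every $0<\varepsilon\leq\sigma^2,$
\begin{equation}
\label{hair}
0<\m-\capa(\partial M)\leq\frac{1}{2(n-1)\omega_{n-1}}\int_M\frac{(h^2-\sigma+\varepsilon)_+}{\varepsilon}\,(1+h^2)\,\rho\,dV.
\end{equation}
The threshold $\sigma$ is optimal.
\end{theorem}

Here the matter need not have compact support. By \eqref{hair}, the whole excess of the mass over its vacuum value is controlled by the energy in the region $\{h^2>\sigma-\varepsilon\}.$

Our last result bounds the ADM mass by an intrinsic radius. A sphere $\Sigma\subset M^3$ with positive Gauss curvature embeds isometrically in $\mathbb{R}^3$ as a convex surface, whose mean curvature we denote by $H_0.$ Its {\it Brown--York mass} and its {\it mean radius} (half the mean width of the convex surface) are
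$$\m_{BY}(\Sigma)=\frac{1}{8\pi}\int_\Sigma(H_0-H),\qquad r_0(\Sigma)=\frac{1}{8\pi}\int_\Sigma H_0.$$

\begin{theorem}
\label{thmC}
Let $(M^3,g,u)$ be a static space with matter satisfying \eqref{energy}, with $\partial M=\emptyset.$ Let $\Sigma=\partial K$ be an enclosing sphere with positive Gauss and mean curvatures. Then $\m_{BY}(\Sigma)>0$ and
\begin{equation}
\label{BY}
\frac{1}{\m}>\frac{1}{\capa(K)}+\frac{1}{(1+\Omega)\,\m_{BY}(\Sigma)}.
\end{equation}
If in addition $H$ is constant and $\Omega\leq1,$ then
\begin{equation}
\label{hoop}
\frac{2\m}{r_0(\Sigma)}<1-\frac{1}{(1+2\Omega)^2}\leq\frac{8}{9}.
\end{equation}
\end{theorem}

\begin{remark}
Andr\'easson's theorem also applies to the spheres of symmetry lying inside the body. We do not treat surfaces that cut through the matter. Likewise, the length in Theorem \ref{thmB} matches the one in \cite{NQS} on a Schwarzschild background, but we make no claim about the area radius of heavy hair.
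\end{remark}

Our starting point is the proof of Theorem 3 in the work of Di\'ogenes, Gadelha and Ribeiro \cite{DGR} on quasi-Einstein manifolds. There, a conformal change and the positive mass theorem convert a one-sided bound for the Laplacian of the potential into a sharp estimate. Condition \eqref{energy} is a bound of this kind. The conformal method goes back to Bunting and Masood-ul-Alam \cite{BM}. For perfect fluids, the metric $(\frac{1+u}{2})^4g$ was used in \cite{MuA87,LM} to restrict the equation of state, and that computation already leads to Corollary \ref{corA}(1) when $u$ is subharmonic. However, the surface of a general body is not a level set of $u,$ so we do not take the conformal factor to be a function of $u.$ Instead it solves a Schr\"odinger equation of the same type as $u,$ with a smaller coupling constant, and we compare the two through their variational principles.

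Section \ref{background} collects the facts we need about static spaces. Section \ref{secA} contains the proofs of Theorem \ref{thmA} and Corollary \ref{corA}. Theorems \ref{thmB} and \ref{thmC} are proved in Sections \ref{secB} and \ref{secC}.

\section{Background}
\label{background}

Throughout the paper we use the notation
$$Q=\frac{n-2}{4(n-1)}R=\frac{n-2}{2(n-1)}\rho,\qquad \lambda=1+\frac1\sigma>2,\qquad d\mu=\frac{dV}{(n-2)\omega_{n-1}}.$$
The trace of \eqref{system} is
\begin{equation}
\label{lapse}
\Delta u=qu,\qquad q=\frac{(n-2)\rho+\tr S}{n-1}.
\end{equation}
Since $\lambda=\frac{2(n-2+\Omega)}{n-2},$ the condition $\tr S\leq\Omega\rho$ is equivalent to
\begin{equation}
\label{onesided}
q\leq\lambda Q.
\end{equation}
Both $q$ and $Q$ are bounded and integrable. On $\partial M$ we have $\nabla^2u=0$ by \eqref{system} and \eqref{lapse}, and $\nabla u\neq0$ by the Hopf lemma. Hence $\partial M$ is totally geodesic.

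After decreasing $\tau,$ we may assume $\tau<n-2.$ If $f-1=O_2(|x|^{-\tau})$ and $\Delta f$ is integrable, the {\it flux}
$$\Phi(f)=\frac{1}{(n-2)\omega_{n-1}}\lim_{s\to\infty}\int_{|x|=s}\partial_\nu f$$
exists. The following equality of the Komar and ADM masses is classical \cite{Beig}.

\begin{lemma}
\label{komar}
For a static space with matter, $\Phi(u)=\m.$
\end{lemma}

\begin{proof}
Let $Z=x^i\partial_i.$ The ADM mass is given by (see \cite{MT})
$$\m=-\frac{1}{(n-1)(n-2)\omega_{n-1}}\lim_{s\to\infty}\int_{|x|=s}\Big(Ric-\frac R2g\Big)(Z,\nu).$$
By \eqref{system}, with $\Delta_0$ the Euclidean Laplacian,
$$Ric-\frac R2g=S+\partial^2u-(\Delta_0u)\delta+O(|x|^{-2-2\tau}).$$
Since $2\tau>n-2,$ the error term does not contribute, and we may use the Euclidean normal and area element. The contribution of $S$ tends to zero along a sequence of radii, because $|S|$ is integrable. Finally,
$$\big(\partial^2u-(\Delta_0u)\delta\big)(Z,\nu)=-(n-1)\partial_\nu u-s\,\Delta_{\{|x|=s\}}u,$$
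and the last term integrates to zero.
\end{proof}

Let $\mathcal D$ be the completion of $C_c^\infty(M\setminus\partial M)$ for the inner product $(\varphi,\psi)=\int_M\langle\nabla\varphi,\nabla\psi\rangle d\mu,$ with norm $\|\cdot\|.$ By the Sobolev inequality, $\mathcal D\subset L^{\frac{2n}{n-2}}.$ As $2\tau>n-2,$ the space $\mathcal D$ contains every Lipschitz function that vanishes on $\partial M$ and is $O_1(|x|^{-\tau}).$

Since $Q\geq0,$ the linear theory in weighted spaces (cf. \cite{Bartnik}) provides smooth functions $h,w_0,w_1,$ each of the form $1+O_2(|x|^{-\tau}),$ such that
\begin{equation}
\label{linear}
\begin{array}{llll}
\Delta h=0,\quad&\Delta w_0=Qw_0,\quad&\Delta w_1=Qw_1\quad&\hbox{in $M,$}\\
h=0,&w_0=0,&\partial_\nu w_1=0&\hbox{on $\partial M.$}
\end{array}
\end{equation}
If $\partial M=\emptyset,$ then $h=1$ and $w_0=w_1.$ The maximum principle and the Hopf lemma give $w_0>0$ in the interior, and
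\begin{equation}
\label{order}
w_0\leq h\leq1,\qquad w_0\leq w_1,\qquad 0<w_1\leq1.
\end{equation}
Because $h$ is harmonic, $\int_M\langle\nabla h,\nabla\varphi\rangle d\mu=0$ for $\varphi\in\mathcal D.$ Thus
\begin{equation}
\label{orth}
\int_M|\nabla(h-\varphi)|^2d\mu=\capa(\partial M)+\|\varphi\|^2\qquad\hbox{for all }\varphi\in\mathcal D.
\end{equation}

If $w>0$ solves $\Delta w=Qw$ and $w-1=O_2(|x|^{-\tau}),$ then $\overline g=w^{\frac{4}{n-2}}g$ is scalar-flat, and its ADM mass is
\begin{equation}
\label{confmass}
\m(\overline g)=\m-2\Phi(w).
\end{equation}
We use the positive mass theorem in the following form. On a complete asymptotically flat manifold without boundary, with finitely many ends and nonnegative integrable scalar curvature, each end has nonnegative mass. See \cite{SY79,Witten}, and \cite{SY17,BW} for arbitrary dimension. The statement remains true for $C^2$ metrics that are smooth on each side of a compact hypersurface \cite{MiaoCorner}.

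We close this section by checking Example \ref{ex2}, where $\rho$ and $S$ are defined by \eqref{system}. The function $U$ is superharmonic and not harmonic, so $\rho\geq0$ and $\rho\not\equiv0.$ Since $U^{-\frac{4}{n-2}}g$ is flat, $1/U$ solves $\Delta w=Qw.$ Hence $\Delta u=Q(1+u).$ As $U\leq\frac{2}{1+\sigma},$ we have $u\geq\sigma,$ and so $q=(1+1/u)Q\leq\lambda Q.$

\section{The Proofs of Theorem \ref{thmA} and Corollary \ref{corA}}
\label{secA}

In this section and the next we assume \eqref{energy}, and we set
$$X=\m-\capa(\partial M),\qquad a=h-w_0\in\mathcal D.$$
We need two estimates for $X.$ The upper one comes from the potential.

\begin{lemma}
\label{upper}
For every $\varphi\in\mathcal D,$
$$X\leq\|\varphi\|^2+\lambda\int_MQ\,(h-\varphi)^2d\mu.$$
\end{lemma}

\begin{proof}
The functional $\mathcal F(f)=\int_M(|\nabla f|^2+qf^2)d\mu$ is continuous on $h+\mathcal D=u+\mathcal D,$ because $q\in L^1\cap L^\infty.$ By \eqref{lapse} and Lemma \ref{komar},
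$$\mathcal F(u)=\int_M{\rm div}(u\nabla u)\,d\mu=\Phi(u)=\m.$$
For $\psi\in C_c^\infty(M\setminus\partial M),$ integration by parts and \eqref{lapse} give
$$\mathcal F(u+\psi)-\mathcal F(u)=\int_M(|\nabla\psi|^2+q\psi^2)d\mu=\int_Mu^2\Big|\nabla\frac\psi u\Big|^2d\mu\geq0.$$
By density, $\m\leq\mathcal F(h-\varphi)$ for all $\varphi\in\mathcal D.$ The lemma now follows from \eqref{onesided} and \eqref{orth}.
\end{proof}

The lower estimate comes from a conformal change. It combines the passage to a scalar-flat metric used in \cite{SY79} with the doubling of \cite{BM,Bray}.

\begin{lemma}
\label{lower}
Let $s_0=\int_MQhw_0\,d\mu$ and $s_1=\int_MQw_1\,d\mu.$ Then
\begin{equation}
\label{s01}
s_0=\|a\|^2+\int_MQw_0^2\,d\mu,\qquad s_1=\int_M(|\nabla w_1|^2+Qw_1^2)\,d\mu,
\end{equation}
and
$$0<2s_0\leq s_0+s_1\leq X.$$
\end{lemma}

\begin{proof}
Since $-\Delta a=Qw_0,$ we have
\begin{equation}
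\label{weak}
(a,\varphi)=\int_MQw_0\varphi\,d\mu\qquad\hbox{for all }\varphi\in\mathcal D.
\end{equation}
The choice $\varphi=a$ gives the first formula in \eqref{s01}. Integrating $\Delta w_1$ and ${\rm div}(w_1\nabla w_1)$ shows that both sides of the second formula equal $\Phi(w_1).$ Integrating ${\rm div}(w_0\nabla w_0)$ and using \eqref{orth}, we find $\Phi(w_0)=\capa(\partial M)+s_0.$ Also $0<s_0\leq s_1$ by \eqref{energy} and \eqref{order}. It therefore remains to show that
\begin{equation}
\label{fluxes}
\Phi(w_0)+\Phi(w_1)\leq\m.
\end{equation}

If $\partial M=\emptyset,$ this is the positive mass theorem together with \eqref{confmass}, for $w=w_0=w_1.$

Otherwise, double $M$ along its boundary. Since $\partial M$ is totally geodesic, the doubled metric is $C^2$ in Fermi coordinates. Extend $w_1$ evenly and $w_0$ oddly. Both extensions are $C^2$: we have $\partial_\nu w_1=0,$ and $\partial_\nu^2w_0=\Delta w_0=0$ on $\partial M.$ For $0<t<1,$ the function
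$$w=\frac{w_1+tw_0}{1+t}$$
solves $\Delta w=Qw$ on the double and is positive by \eqref{order}. It tends to $1$ in the original end and to $\frac{1-t}{1+t}$ in the other. So $w^{\frac{4}{n-2}}g$ is complete, scalar-flat and has two asymptotically flat ends. The positive mass theorem and \eqref{confmass} yield
$$\m\geq\frac{2}{1+t}\big(\Phi(w_1)+t\,\Phi(w_0)\big).$$
Letting $t\to1$ proves \eqref{fluxes}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmA}}

\begin{proof}
The competitors in the definition of $\capa(K)$ form a convex subset of $h+\mathcal D.$ By \eqref{orth}, a minimizing sequence converges to a function $h-z$ with $z\in\mathcal D.$ It satisfies $z=h$ almost everywhere on $K,$ and
$$D:=\|z\|^2=\capa(K)-\capa(\partial M).$$
Since $Q$ vanishes outside $K,$ \eqref{weak} gives $(a,z)=s_0.$ In particular $D>0.$ We claim that
\begin{equation}
\label{CS}
\|a\|^2>\frac{s_0^2}{D}.
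\end{equation}
By the Cauchy--Schwarz inequality, this can fail only if $a$ is a multiple of $z.$ In that case $w_0$ is a multiple of $h$ on the nonempty open set $\{\rho>0\}\setminus\partial M,$ and so it is harmonic there. This contradicts $\Delta w_0=Qw_0>0.$

We apply Lemma \ref{upper} to $\varphi=\theta a+(1-\theta)z,$ with $\theta>0.$ On $K$ we have $h-\varphi=\theta w_0.$ Hence, by \eqref{s01},
$$X\leq\theta^2\|a\|^2+2\theta(1-\theta)s_0+(1-\theta)^2D+\lambda\theta^2\big(s_0-\|a\|^2\big).$$
The total coefficient of $\|a\|^2$ is negative. Writing $x=s_0/D$ and using \eqref{CS}, we obtain
$$\frac XD<(1-\theta+\theta x)^2+\lambda\theta^2x(1-x).$$
Choose $\theta=\frac{1}{1+(\lambda-1)x}.$ Then $1-\theta+\theta x=\lambda x\theta,$ and the right-hand side equals $\lambda x\theta.$ Since $X\geq2s_0>0$ by Lemma \ref{lower}, it follows that
$$\frac\lambda X>\frac1{s_0}+\frac{\lambda-1}{D}\geq\frac2X+\frac{\lambda-1}{D}.$$
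Therefore
$$X<\frac{\lambda-2}{\lambda-1}\,D=(1-\sigma)D,$$
which is \eqref{main}.

In Example \ref{ex2} we have $\m=(1-u_0)\capa(K),$ with $u_0>\sigma$ as close to $\sigma$ as we wish. So the constant cannot be improved.
\end{proof}

\subsection{Proof of Corollary \ref{corA}}

\begin{proof}
Suppose that $u\leq\sigma$ on $\partial K,$ and let $\sigma<t<1.$ Define $f=0$ on $K$ and $f=\frac{(u-t)_+}{1-t}$ outside $K.$ This function is Lipschitz, vanishes near $K,$ and is $1+O_1(|x|^{-\tau}).$ It can therefore be made equal to $1$ near infinity at an arbitrarily small cost in energy. Since $f\Delta u=0,$ Lemma \ref{komar} gives
$$\capa(K)\leq\int_M|\nabla f|^2d\mu=\frac{1}{1-t}\int_M\langle\nabla u,\nabla f\rangle d\mu=\frac{\m}{1-t}.$$
Letting $t\to\sigma$ contradicts Theorem \ref{thmA}. This proves (1).

For (2) we use a theorem of Miao \cite{MiaoRatio}. Let $E$ be a complete, orientable, one-ended asymptotically flat $3$-manifold with nonnegative scalar curvature, connected boundary $\Sigma$ and $H_2(E,\Sigma)=0.$ Then
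$$\frac{\m}{\capa(\Sigma)}\geq1-\Big(\frac{1}{16\pi}\int_\Sigma H^2\Big)^{\frac12}.$$
This applies to the exterior of an enclosing sphere, where $\capa(\Sigma)=\capa(K).$ By Theorem \ref{thmA}, we get $\frac{1}{16\pi}\int_\Sigma H^2>\sigma^2,$ which is the assertion.
\end{proof}

\section{The Proof of Theorem \ref{thmB}}
\label{secB}

We again compare Lemmas \ref{upper} and \ref{lower}, now with a test function built from both $w_0$ and $w_1.$ Set $b=1-w_1$ and
$$E=\|a\|^2+\int_M|\nabla b|^2d\mu,\qquad N=\int_MQ\,(w_0^2+w_1^2)\,d\mu,$$
$$I=\int_M(h^2-\sigma)\,Q\,(w_0^2+w_1^2)\,d\mu.$$

\begin{lemma}
\label{lemI}
We have
$$X\leq\frac{1+\sigma^2}{(1+\sigma)^2}\,E+N+\frac{I}{\sigma(1+\sigma)}.$$
\end{lemma}

\begin{proof}
The functions $hb$ and $hb^2$ belong to $\mathcal D,$ and
$$|\nabla(hb)|^2=h^2|\nabla b|^2+\langle\nabla h,\nabla(hb^2)\rangle.$$
The last term integrates to zero, so $\|hb\|^2\leq\int_M|\nabla b|^2d\mu.$ Take
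$$\varphi=\frac{\sigma a+hb}{1+\sigma},\qquad\hbox{so that}\qquad h-\varphi=\frac{\sigma w_0+hw_1}{1+\sigma}.$$
The Cauchy--Schwarz inequality gives $\|\varphi\|^2\leq\frac{1+\sigma^2}{(1+\sigma)^2}E.$ Since $\lambda=\frac{1+\sigma}{\sigma},$ it also gives
$$\lambda(h-\varphi)^2\leq\frac{\sigma^2+h^2}{\sigma(1+\sigma)}(w_0^2+w_1^2)=\Big(1+\frac{h^2-\sigma}{\sigma(1+\sigma)}\Big)(w_0^2+w_1^2).$$
We insert these two bounds into Lemma \ref{upper}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmB}}

\begin{proof}
Lemma \ref{lower} states that $E+N=s_0+s_1\leq X.$ Together with Lemma \ref{lemI}, this implies
\begin{equation}
\label{EI}
E\leq\frac{1+\sigma}{2\sigma^2}\,I.
\end{equation}
As $\rho\not\equiv0,$ the function $w_1$ is not constant, so $E>0.$ Hence $I>0,$ and $\rho$ cannot vanish identically on $\{h^2>\sigma\}.$

Now substitute \eqref{EI} into Lemma \ref{lemI}. For $0<\varepsilon\leq\sigma^2$ we find
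$$X\leq N+\frac{1+\sigma}{2\sigma^2}\,I\leq N+\frac I\varepsilon=\int_M\frac{h^2-\sigma+\varepsilon}{\varepsilon}\,Q\,(w_0^2+w_1^2)\,d\mu.$$
By \eqref{order}, $w_0^2+w_1^2\leq1+h^2.$ Since $Q\,d\mu=\frac{\rho\,dV}{2(n-1)\omega_{n-1}}$ and $X>0,$ we obtain \eqref{hair}.

To see that $\sigma$ is optimal, we surround a Schwarzschild black hole of mass $m_0$ by a light Einstein cluster. Let
$$g=\frac{dr^2}{F}+r^2g_{\mathbb{S}^{n-1}},\qquad F=1-\frac{2m(r)}{r^{n-2}},\qquad \frac{ru'}{u}=\frac{(n-2)(1-F)}{2F},$$
with $u\to1$ at infinity. Fix a compact interval $J$ on which $1-2m_0r^{2-n}>\sigma.$ Let $m(r)$ be smooth and nondecreasing, equal to $m_0$ before $J$ and to $m_0+\eta$ after $J.$ Then $\rho\geq0$ is supported in $J,$ the radial pressure vanishes, and the conservation law gives $\tr S=\rho\,ru'/u.$ For small $\eta>0$ we have $F\geq\sigma$ on $J,$ that is, $ru'/u\leq\Omega$ there. So \eqref{energy} holds. As $\eta\to0,$ the function $h^2$ converges to $1-2m_0r^{2-n}$ on $J.$ By choosing $J$ suitably, we can thus confine the matter to $\{h^2<\sigma'\}$ for any given $\sigma'>\sigma.$
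\end{proof}

\section{The Proof of Theorem \ref{thmC}}
\label{secC}

In this section $n=3$ and $\partial M=\emptyset,$ so $h=1,$ $X=\m$ and $\lambda=2(1+\Omega).$ As in \cite{DGR}, we use a conformal factor equal to $1$ on the boundary, which leaves the induced metric unchanged. See \cite{MMT} for a related use of such factors in capacity estimates.

We need the theorem of Shi and Tam \cite{ShiTam}. If a compact oriented $3$-manifold has nonnegative scalar curvature, and its boundary has positive Gauss and mean curvatures, then $\int H\leq\int H_0$ on each boundary component.

\begin{lemma}
\label{lemBY}
Let $w$ solve $\Delta w=Qw$ in $K,$ with $w=1$ on $\Sigma.$ Then $w$ is not constant, and
$$\int_K(|\nabla w|^2+Qw^2)\,d\mu\leq\frac12\,\m_{BY}(\Sigma).$$
\end{lemma}

\begin{proof}
The maximum principle gives $0<w\leq1,$ so $\partial_\nu w\geq0$ for the outward normal $\nu.$ Since $Q\not\equiv0,$ $w$ is not constant. The metric $w^4g$ on $K$ is scalar-flat and induces the same metric on $\Sigma$ as $g.$ Its boundary mean curvature is $H+4\partial_\nu w>0.$ By the Shi--Tam theorem,
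$$\int_K(|\nabla w|^2+Qw^2)\,d\mu=\frac{1}{4\pi}\int_\Sigma\partial_\nu w\leq\frac{1}{16\pi}\int_\Sigma(H_0-H).$$
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmC}}

\begin{proof}
Write $C=\capa(K)$ and $B=\m_{BY}(\Sigma).$ By Lemma \ref{lemBY}, $B>0.$ Let $v$ be the harmonic function outside $K$ with $v=0$ on $\Sigma$ and $v\to1$ at infinity, so that $C=\int_{M\setminus K}|\nabla v|^2d\mu.$ For $t>0,$ define $f=tw$ in $K$ and $f=t+(1-t)v$ outside $K.$ Then $1-f\in\mathcal D,$ and Lemmas \ref{upper} and \ref{lemBY} give
$$\m\leq t^2\int_K(|\nabla w|^2+\lambda Qw^2)\,d\mu+(1-t)^2C<\frac\lambda2\,t^2B+(1-t)^2C.$$
The second inequality is strict because $\lambda>1$ and $\nabla w\not\equiv0.$ Minimizing in $t,$ and recalling that $\m>0,$ we obtain $\frac1\m>\frac1C+\frac{2}{\lambda B}.$ This is \eqref{BY}.

Suppose now that $\Omega\leq1,$ that is, $\sigma\geq1/3.$ By Theorem \ref{thmA}, $y=1-\m/C$ lies in $(\sigma,1).$ Inequality \eqref{BY} says that $B/2>\m/(\lambda y).$ Hence
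$$\frac1\m\Big(C+\frac B2\Big)>\frac{1}{1-y}+\frac{1}{\lambda y}.$$
The right-hand side is nondecreasing wherever $\lambda y^2\geq(1-y)^2.$ This holds for all $y\in[\sigma,1),$ because $\lambda\sigma^2=\sigma(1+\sigma)\geq(1-\sigma)^2.$ Evaluating at $y=\sigma,$ we get
\begin{equation}
\label{radius}
C+\frac B2>\frac{2\m}{1-\sigma^2}.
\end{equation}

It remains to bound the left-hand side by $r_0(\Sigma).$ Bray and Miao \cite{BrayMiao} proved that an asymptotically flat $3$-manifold with nonnegative scalar curvature, diffeomorphic to the exterior of a ball and with boundary $\Sigma,$ satisfies
$$2C\leq r(\Sigma)\Big(1+\Big(\frac{1}{16\pi}\int_\Sigma H^2\Big)^{\frac12}\Big).$$
Their decay hypotheses hold here, since a static vacuum end is Schwarzschild to leading order in suitable coordinates (cf. \cite{BM}). When $H$ is a positive constant, the inequality becomes $2C\leq r(\Sigma)+\frac{1}{8\pi}\int_\Sigma H.$ Therefore
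$$2C+B\leq r(\Sigma)+r_0(\Sigma)\leq2r_0(\Sigma),$$
where the last step is Minkowski's inequality for convex surfaces in $\mathbb{R}^3.$ Combining this with \eqref{radius} proves \eqref{hoop}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} L. Andersson, R. Beig and B. Schmidt, {\it Static self-gravitating elastic bodies in Einstein gravity}, Comm. Pure Appl. Math. 61 (2008), 988--1023.

\bibitem{Andreasson} H. Andr\'easson, {\it Sharp bounds on $2m/r$ of general spherically symmetric static objects}, J. Differential Equations 245 (2008), 2243--2266.

\bibitem{AKR} H. Andr\'easson, M. Kunze and G. Rein, {\it Existence of axially symmetric static solutions of the Einstein--Vlasov system}, Comm. Math. Phys. 308 (2011), 23--47.

\bibitem{Bartnik} R. Bartnik, {\it The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986), 661--693.

\bibitem{Beig} R. Beig, {\it Arnowitt--Deser--Misner energy and $g_{00}$}, Phys. Lett. A 69 (1978), 153--155.

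\bibitem{Bray} H. Bray, {\it Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001), 177--267.

\bibitem{BrayMiao} H. Bray and P. Miao, {\it On the capacity of surfaces in manifolds with nonnegative scalar curvature}, Invent. Math. 172 (2008), 459--475.

\bibitem{BW} S. Brendle and Y. Wang, {\it A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{Buchdahl} H. A. Buchdahl, {\it General relativistic fluid spheres}, Phys. Rev. 116 (1959), 1027--1034.

\bibitem{BM} G. Bunting and A. K. M. Masood-ul-Alam, {\it Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation 19 (1987), 147--154.

\bibitem{CP} V. Cardoso and P. Pani, {\it Testing the nature of dark compact objects: a status report}, Living Rev. Relativ. 22 (2019), 4.

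\bibitem{DGR} R. Di\'ogenes, T. Gadelha and E. Ribeiro Jr, {\it Geometry of compact quasi-Einstein manifolds with boundary}, Manuscripta Math. 169 (2022), 167--183.

\bibitem{Harvie} B. Harvie, {\it A Penrose-type inequality for static spacetimes}, arXiv:2410.12203.

\bibitem{Hod11} S. Hod, {\it Hairy black holes and null circular geodesics}, Phys. Rev. D 84 (2011), 124030.

\bibitem{Hod14} S. Hod, {\it Rotating black holes can have short bristles}, Phys. Lett. B 739 (2014), 196--200.

\bibitem{KS} P. Karageorgis and J. Stalker, {\it Sharp bounds on $2m/r$ for static spherical objects}, Classical Quantum Gravity 25 (2008), 195021.

\bibitem{KK} B. Kleihaus and J. Kunz, {\it Static black-hole solutions with axial symmetry}, Phys. Rev. Lett. 79 (1997), 1595--1598.

\bibitem{LM} L. Lindblom and A. K. M. Masood-ul-Alam, {\it Limits on the adiabatic index in static stellar models}, in Directions in General Relativity, vol. 2, Cambridge Univ. Press, 1993.

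\bibitem{MMT} C. Mantoulidis, P. Miao and L.-F. Tam, {\it Capacity, quasi-local mass, and singular fill-ins}, J. Reine Angew. Math. 768 (2020), 55--92.

\bibitem{MuA87} A. K. M. Masood-ul-Alam, {\it On spherical symmetry of static perfect fluid spacetimes and the positive-mass theorem}, Classical Quantum Gravity 4 (1987), 625--633.

\bibitem{MuA07} A. K. M. Masood-ul-Alam, {\it Proof that static stellar models are spherical}, Gen. Relativity Gravitation 39 (2007), 55--85.

\bibitem{MiaoCorner} P. Miao, {\it Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002), 1163--1182.

\bibitem{MiaoRatio} P. Miao, {\it Mass, capacitary functions, and the mass-to-capacity ratio}, Peking Math. J. 8 (2025); arXiv:2207.03467.

\bibitem{MT} P. Miao and L.-F. Tam, {\it Evaluation of the ADM mass and center of mass via the Ricci tensor}, Proc. Amer. Math. Soc. 144 (2016), 753--761.

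\bibitem{NQS} D. N\'u\~nez, H. Quevedo and D. Sudarsky, {\it Black holes have no short hair}, Phys. Rev. Lett. 76 (1996), 571--574.

\bibitem{SY79} R. Schoen and S.-T. Yau, {\it On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979), 45--76.

\bibitem{SY17} R. Schoen and S.-T. Yau, {\it Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. 24, Int. Press, 2022, 441--480.

\bibitem{ShiTam} Y. Shi and L.-F. Tam, {\it Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002), 79--125.

\bibitem{Witten} E. Witten, {\it A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981), 381--402.

\bibitem{Wright} M. Wright, {\it Buchdahl type inequalities in $d$-dimensions}, Classical Quantum Gravity 32 (2015), 215005.

\end{thebibliography}

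\end{document}
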